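\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\on}{\operatorname}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Alg}{\mathsf{A}}
\newcommand{\Relax}{\on{Relax}}
\newcommand{\one}{\mathbf{1}}

\title{Unfriendly Bisections: An Exact Algorithm in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

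\begin{abstract}
Suppose that the vertices of a graph are to be split into two halves, and that each vertex wants at least half of its neighbors to be on the other side. We give a randomized polynomial-time algorithm which with high probability finds such an ``unfriendly'' bisection of $\mb{G}(n,1/2)$, with no exceptional vertices. It also finds a bisection in which every vertex $v$ has at least $\lfloor\deg(v)/2\rfloor$ neighbors on its own side, and for even $n$ the rounding can be removed with probability at least $1/2-o(1)$. The algorithm of Ferber, Kwan, Narayanan, Sah, and Sawhney, which resolved a conjecture of F\"uredi, allows $\eps n$ exceptional vertices.

The proof does not follow the trajectory of local search. It combines a comparison of two runs on correlated inputs, a measure-preserving perturbation of the input, and a local limit computation for two replicas.
\end{abstract}

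\maketitle

\section{Introduction}
Many problems about networks ask for a division into two groups in which no single vertex would rather change sides. Such divisions are the local optima of cut problems, and in statistical physics they are the metastable states of spin glasses. If every vertex prefers to be separated from its neighbors and the groups may have any size, then one can simply move discontented vertices until none remain. This argument breaks down once the groups must be equal. One can swap pairs instead, but swapping may stall with one side content and the other not.

\begin{definition}
A \emph{bisection} of a graph is a partition of its vertices into two parts whose sizes differ by at most one. Let $\on{own}(v)$ and $\on{opp}(v)$ be the numbers of neighbors of $v$ in its own part and in the opposite part. The bisection is \emph{unfriendly} if $\on{opp}(v)\ge\on{own}(v)$ for all $v$, and \emph{friendly} if $\on{own}(v)\ge\on{opp}(v)$ for all $v$. It is \emph{friendly up to rounding} if $\on{own}(v)\ge\lfloor\deg(v)/2\rfloor$ for all $v$.
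\end{definition}

F\"uredi conjectured in 1988 that $\mb{G}(n,1/2)$ typically has a bisection which is friendly at all but $o(n)$ vertices (see \cite[Problem~91]{Gre}). Ferber, Kwan, Narayanan, Sah, and Sawhney \cite{FKNSS22} proved this by analyzing a swapping process through the degree information it reveals. Their process runs in time $O_\eps(n^2)$ and leaves at most $\eps n$ exceptional vertices. Minzer, Sah, and Sawhney \cite{MSS23} then showed, given a computer-checked numerical hypothesis, that there are bisections with no exceptions at all, and even with $\on{own}(v)-\on{opp}(v)=\Omega(\sqrt n)$ for every $v$. The unfriendly version follows by complementation; see also \cite{DGZ23}. That proof is nonconstructive. Finding a gap of order $\sqrt n$ is conjectured to be hard \cite{BAKZ22,MSS23}, and Huang and Sellke \cite{HS25} proved low-degree hardness for the spin glass version. These works leave open the basic algorithmic problem, in which there is no gap and there are no exceptions.

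\begin{question}
Can one find an unfriendly bisection of $\mb{G}(n,1/2)$ in polynomial time with high probability? Can one find a friendly one?
\end{question}

We answer the first question, and we answer the second up to rounding.

\begin{theorem}\label{thm:main}
There is a randomized polynomial-time algorithm which, given $G\sim\mb{G}(n,1/2)$, finds with probability $1-o(1)$ both an unfriendly bisection of $G$ and a bisection which is friendly up to rounding. If $n$ is even, then with probability at least $1/2-o(1)$ it also finds a friendly bisection.
\end{theorem}
\begin{remark}
We have not been able to raise $1/2-o(1)$ to $1-o(1)$ in the last statement. The obstacle is the parity of the vectors that local search returns; see Theorem~\ref{thm:hit}. The exponent in the running time is large and has not been optimized.
\end{remark}

We deduce Theorem~\ref{thm:main} from a statement about the Sherrington--Kirkpatrick model. Let $Q=\{\pm1\}^n$, with Hamming distance $d(\cdot,\cdot)$, and let $\mc{W}$ be the set of symmetric $n\times n$ matrices with zero diagonal and all other entries $\pm1$. For $W\in\mc{W}$ and $x\in Q$ define the \emph{energy} and the \emph{margins} by
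\[H_W(x)=\ip{x}{Wx},\qquad m_v(W,x)=x_v(Wx)_v.\]
We call $x$ \emph{stable} for $W$ if all margins are nonnegative.

\begin{theorem}\label{thm:spin}
There is a randomized polynomial-time algorithm which takes $W\in\mc{W}$ and $y,r\in Q$ and returns a list of vectors stable for $W$, such that the following holds when $W,y,r$ are independent and uniform. If $n$ is odd, then with probability $1-o(1)$ the list contains an $x$ with $|\ip xy|=1$ and $\ip xy\ip xr\le0$. If $n$ is even, then with probability at least $1/2-o(1)$ it contains an $x$ with $\ip xy=0$.
\end{theorem}

\subsection{Strategy}
A run of local search that ignores $y$ satisfies $|\ip xy|\le1$ with probability of order $n^{-1/2}$. Repeating it need not help, since for all we know the runs might end in nearly the same place. We do not exclude this possibility. Instead we prove that if it happens, then the search can be steered.

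Section~\ref{sec:search} builds a search whose outputs have few vertices of small margin and which can be transported to a slightly different matrix without moving far. Section~\ref{sec:steer} runs it on perturbed copies of $W$. If the outputs are spread out, we obtain polynomially many well-separated stable vectors. If they cluster, then an identity for two nearby runs shows that one of them responds to the perturbation. We use this to push the output towards a given vector, by changing a bounded number of entries in a typical row while sparing the rows of small margin. Section~\ref{sec:hit} shows that in both cases $\ip xy$ can be made to take a prescribed value exactly.

The bound on small margins is a form of the stability argument of Palmer and Pond \cite{PP79}. Conditioning on one run and treating the perturbation as fresh randomness also appears, for a different purpose, in \cite{HS25}.

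Throughout, $W$ is uniform on $\mc{W}$, and w.o.p.\ means with probability $1-n^{-\omega(1)}$. A pair $(b,b')\in Q^2$ is \emph{$\rho$-correlated} if the pairs $(b_i,b_i')$ are independent, with uniform marginals and $\mb{E}b_ib_i'=\rho$. The \emph{parity} of $x\in Q$ is $\prod_ix_i$. We omit floors where they do not matter.

\section{Local search}\label{sec:search}
The search that we use has the following properties.

\begin{proposition}\label{prop:relax}
There is a deterministic polynomial-time map $(W,x)\mapsto x^*=\Relax(W,x)$ such that $x^*$ is stable for $W$ and $d(x,x^*)\le H_W(x^*)-H_W(x)$. Moreover, w.o.p.\ $\|W\|\le3\sqrt n$ and every output $x^*$ satisfies the following, where $N(s)=|\{v:m_v(W,x^*)\le s\}|$.
\begin{enumerate}[(i)]
\item $H_W(x^*)\ge n^{3/2}$.
\item $N(s)\le3200\cdot3^s\log n$ for all integers $s\ge0$.
\item $N(s)\le3200\log n$ if $n$ is sufficiently large in terms of $s$.
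\end{enumerate}
\end{proposition}

\subsection{The moves}
Let $G_x$ be the graph in which $u\sim v$ when $x_ux_vW_{uv}=1$. Flipping the coordinates in a set $T$ increases the energy by
\begin{equation}\label{eq:flip}
4\sum_{u,v\in T}x_ux_vW_{uv}-4\sum_{v\in T}m_v(W,x).
\end{equation}
Let $x^{\rm gr}$ be the greedy vector of \cite{ALR87}, in which $x_v^{\rm gr}$ is the sign of $\sum_{u<v}W_{uv}x_u^{\rm gr}$ (with $\on{sign}0=1$). The algorithm $\Relax$ considers three kinds of moves.
\begin{enumerate}[{\bfseries{M\arabic{enumi}}}]
\item Replace $x$ by $x^{\rm gr}$.
\item For some $0\le s\le n$, flip a clique of size $s+2$ in $G_x$, if the following procedure finds one. Start from $\{v:m_v\le s\}$, and repeatedly select a vertex of maximum degree in the current set and pass to its neighborhood there.
\item Flip at most $\log\log n$ of the $3200\log n$ vertices of smallest margin.
\end{enumerate}
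It performs any move which changes $k\ge1$ coordinates and gains at least $k$ in energy, and it stops when there is none.

\begin{proof}[Proof of Proposition~\ref{prop:relax}]
There are polynomially many moves to examine at each step and at most $2n^2$ steps. The distance bound is immediate, and stability follows from \textbf{M3} and \eqref{eq:flip}. The bound on $\|W\|$ is standard. The energy of $x^{\rm gr}$ is twice the sum of the absolute values of independent sums of $0,1,\ldots,n-1$ random signs. Thus w.o.p.\ it is $(\frac43\sqrt{2/\pi}+o(1))n^{3/2}\ge1.05n^{3/2}$, and \textbf{M1} gives (i).

For fixed $x$ and a fixed set $U$ of size $k$, Hoeffding's inequality gives $\sum_{u,v\in U}x_ux_vW_{uv}\ge-k^2/10$ except with probability $e^{-k^2/400}$. There are at most $(2n)^k$ choices of $(U,x|_U)$. Hence w.o.p., for every $x$ and every $U$ with $|U|\ge800\log n$, the graph $G_x[U]$ has average degree at least $0.44|U|$.

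If (ii) fails, then the procedure in \textbf{M2} retains at least a third of its current set in each of its first $s+1$ steps, so it finds a clique. By \eqref{eq:flip} this move gains at least $4(s+2)$, a contradiction.

If (iii) fails, let $U$ be the set in \textbf{M3}. At least a fifth of the vertices of $G_{x^*}[U]$ have degree at least $0.3|U|\ge800\log n$. Each of their neighborhoods spans $\Omega(|U|^2)$ edges, so $U$ spans $\Omega(|U|^3)$ triangles. Erd\H{o}s \cite{Erd64} proved that for fixed $t$, every sufficiently large $3$-uniform hypergraph of positive density contains a complete $3$-partite hypergraph with parts of size $t$. So $G_{x^*}[U]$ contains $K_{t,t,t}$ with $t=s+1$. Flipping it gains at least $4(6t^2-3t^2-3ts)=12t$, again a contradiction.
\end{proof}

\subsection{Searching along a path of matrices}
Let $D=\lfloor n^{2/5}\rfloor$ and $\tau=D/n$. Let $W^\tau$ be obtained from $W$ by resampling each entry above the diagonal independently with probability $\tau$. Define randomized algorithms
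\[\Alg_0(W)=\Relax(W,(1,\ldots,1)),\qquad\Alg_{j+1}(W)=\Relax(W,\Alg_j(W^\tau)),\]
and let $\Alg=\Alg_J$, where $J$ is uniform on $\{0,\ldots,n-1\}$. Separate calls to $\Alg$ use independent coins. Every output of $\Alg$ is an output of $\Relax$.

\begin{lemma}\label{lem:drift}
If $F=\Alg(W^\tau)$, then $\mb{E}\,d(F,\Relax(W,F))=O(n^{9/10})$.
\end{lemma}
\begin{proof}
Let $e_j=\mb{E}H_W(\Alg_j(W))$, so $|e_j|\le n\mb{E}\|W\|=O(n^{3/2})$. Since $W^\tau$ is uniform and $\mb{E}[W\mid W^\tau]=(1-\tau)W^\tau$, we have $\mb{E}H_W(\Alg_j(W^\tau))=(1-\tau)e_j$. The expected distance is therefore at most
\[\frac1n\sum_{j=0}^{n-1}\big(e_{j+1}-(1-\tau)e_j\big)=O\big((n^{-1}+\tau)n^{3/2}\big).\qedhere\]
\end{proof}

\section{Steering}\label{sec:steer}
We have two ways of producing vectors. Both begin with a random set of arcs $\mc{E}$, which contains each pair $\{u,v\}$ independently with probability $\tau$, with a uniformly random orientation. The \emph{background} consists of $\mc{E}$ and the entries of $W$ outside $\mc{E}$. A \emph{completion} is obtained from it by filling in the missing entries uniformly at random. Given the background, let $\nu$ be the law of $\Alg$ applied to a completion. If $F\sim\nu$ is drawn independently of $W$ given the background, then $(W,F)$ is distributed as $(W,\Alg(W^\tau))$.

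The \emph{initial list} consists of the vectors $\Relax(W,F_i)$ for $i\le n^5$, where the $F_i\sim\nu$ are drawn independently for a single background.

A \emph{trial} has as parameters an odd integer $\ell$, a number $\lambda\in(0,1/2]$, and a vector $b\in Q$. Let $g=\lfloor n^{1/100}\rfloor$.
\begin{enumerate}[{\bfseries{T\arabic{enumi}}}]
\item Sample a background and $F\sim\nu$. Give each vertex $v$ an independent uniform color $c(v)\in[g]$. Let $E_{u,j}$ be the set of out-neighbors of $u$ with color $j$, and let $d_{u,j}=|E_{u,j}|$.
\item W.o.p.\ $D/(4g)\le d_{u,j}\le D/g$ for all $u,j$. If not, set $j(u)=0$ for all $u$. If so, each $u$ independently chooses $j(u)=j$ with probability $d_{u,j}/D$, and $j(u)=0$ with the remaining probability. If $j(u)\ge1$, it then chooses a uniformly random $\ell$-set $\Gamma_u\subseteq E_{u,j(u)}$. \emph{Block} $j$ is the set of pairs $uv$ with $j(u)=j$ and $v\in\Gamma_u$.
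\item For each $u$ with $j(u)\ge1$, draw signs $(\widetilde W_{uv})_{v\in\Gamma_u}$ uniformly subject to $\on{sign}\sum_{v\in\Gamma_u}F_v\widetilde W_{uv}=b_u$.
\item Draw independent $\on{Ber}(\lambda)$ variables $\zeta_1,\ldots,\zeta_g$. Form $W'$ from $W$ by using the entries of $\widetilde W$ on every block $j$ with $\zeta_j=1$. Return $x=\Alg(W')$.
\end{enumerate}
The outcome of \textbf{T1} and \textbf{T2} is the \emph{setup} of the trial. It does not depend on $b$. The rest of this section proves the following dichotomy.

\begin{theorem}\label{thm:dichotomy}
Fix $\eps\in(0,1/2)$ and $K,\Lambda\ge1$, and let $R=Kn/\log n$ and $\lambda=1/\lceil1/\eps\rceil$. There is an odd $\ell$ such that with probability $1-O(\eps)-o(1)$, where the implied constant is absolute, at least one of the following holds.
\begin{enumerate}[(a)]
\item The initial list contains $2n^4$ vectors at pairwise distance at least $R/2$.
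\item Given $W$, a trial with uniformly random $b$ has probability at least $n^{-14}$ of the event
\begin{equation}\label{eq:good}
x\text{ is stable for }W,\qquad d(x,F)\le4R,\qquad\ip{x-F}{b}\ge\Lambda\sqrt n.
\end{equation}
\end{enumerate}
\end{theorem}

\subsection{Comparing two completions}
Call $x$ \emph{heavy} if $\nu\{x':d(x,x')\le R\}\ge n^{-11}$, and \emph{light} otherwise. For a completion $W_1$ let
\[\Theta(W_1,x,F)=\frac1D\sum_{(u,v)\in\mc{E}}(x_u-F_u)F_v(W_1)_{uv}.\]
We say that $(W_1,x)$ \emph{beats} $F$ if $d(x,F)\le4R$ and $\Theta(W_1,x,F)\ge\sqrt n/5$.

\begin{lemma}\label{lem:beat}
Let $W_1$ be a completion and $x=\Alg(W_1)$. With probability $1-o(1)$, either $x$ is light or the set of vectors beaten by $(W_1,x)$ has $\nu$-measure at least $n^{-12}$.
\end{lemma}
\begin{proof}
Let $W_2$ be an independent completion of the same background and let $F=\Alg(W_2)$. We first show that w.o.p., if $d(x,F)\le4R$, then $(W_1,x)$ beats $F$ or $(W_2,F)$ beats $x$.

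Condition on $W_1,W_2,x,F$, but not on $\mc{E}$. A pair on which $W_1$ and $W_2$ differ lies in $\mc{E}$. Every other pair lies in $\mc{E}$ independently with probability $\tau/(2-\tau)$, and all orientations are uniform. The pairs of the first kind number at most $nD$ w.o.p., and $W_1+W_2$ vanishes on them. Bernstein's inequality therefore gives w.o.p.
\[\frac1D\sum_{(u,v)\in\mc{E}}\big(x_uF_v(W_1)_{uv}+F_ux_v(W_2)_{uv}\big)=\frac{\ip{x}{(W_1+W_2)F}}{2(2-\tau)n}+o(\sqrt n).\]
Suppose that $d(x,F)\le4R=o(n)$. Proposition~\ref{prop:relax} shows that $\ip{x}{W_1F}$ and $\ip{x}{W_2F}$ are both at least $(1-o(1))n^{3/2}$, so the right side is at least $(1/2-o(1))\sqrt n$. Given the background and $F$, the entries of $W_1$ on $\mc{E}$ are independent uniform signs. Hence $D^{-1}\sum_{\mc{E}}F_uF_v(W_1)_{uv}=o(\sqrt n)$ w.o.p., and the same holds for $x$ and $W_2$. We conclude that
\[\Theta(W_1,x,F)+\Theta(W_2,F,x)\ge(1/2-o(1))\sqrt n,\]
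which proves the assertion.

Now fix the background. A maximal set of heavy points at pairwise distance more than $2R$ has at most $n^{11}$ elements. So the heavy points can be partitioned into at most $n^{11}$ cells of diameter at most $4R$. Let $\mu$ be the conditional probability that $(W_1,x)$ violates the lemma. With probability at least $\mu^2n^{-11}$, both $(W_1,x)$ and $(W_2,F)$ violate it and $x,F$ lie in the same cell. The probability that both violate it and one beats the other is at most $2n^{-12}$. Averaging over the background gives $n^{-11}\mb{E}\mu^2\le2n^{-12}+n^{-\omega(1)}$, so $\mb{E}\mu=o(1)$.
\end{proof}

\subsection{Sparing the vertices of small margin}
We would like the perturbation to avoid the rows in which the output has small margin. These rows depend on the perturbed matrix, so conditioning on this event could distort the law of $W$. The next lemma avoids them with no distortion.

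\begin{lemma}\label{lem:coupling}
Let $\lambda\le1/2$, and let a set $T(z')\subseteq[g]$ be given for each $z'\in\{0,1\}^g$. Let $z'$ be uniform and let $U_1,\ldots,U_g$ be independent and uniform on $[0,1]$. There are functions $q_j=q_j(z',\zeta_1,\ldots,\zeta_{j-1})\in[0,\lambda]$ such that, with $\zeta_j=\one[U_j<q_j]$ and $\Delta=\sum_j(\lambda-q_j)$, the following hold.
\begin{enumerate}[(i)]
\item $z=z'\oplus\zeta$ is uniform, and $\zeta$ vanishes on $T(z')$.
\item $\mb{E}\Delta\le2\lambda\mb{E}|T(z')|$.
\item The probability of each outcome $(z',\zeta)$ is at most $e^{2\Delta}$ times what it would be for independent $\on{Ber}(\lambda)$ variables $\zeta_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $s^j=z'\oplus(\zeta_1,\ldots,\zeta_j,0,\ldots,0)$, and suppose inductively that $s^{j-1}$ is uniform. Set
\[h(s)=\mb{P}[j\notin T(z')\mid s^{j-1}=s],\qquad q_j=\lambda\one[j\notin T(z')]\,h(s^{j-1}\oplus e_j).\]
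Step $j$ moves mass $2^{-g}\lambda h(s)h(s\oplus e_j)$ from $s$ to $s\oplus e_j$, and the same mass back. So $s^j$ is uniform, which proves (i). We have $\lambda-q_j\le\lambda\one[j\in T(z')]+\lambda(1-h(s^{j-1}\oplus e_j))$, and each of these terms has mean $\lambda\mb{P}[j\in T(z')]$. This proves (ii). Finally, $q_j/\lambda\le1$ and $(1-q_j)/(1-\lambda)\le e^{2(\lambda-q_j)}$, which proves (iii).
\end{proof}

\subsection{Changing the measure}
Consider a trial with uniform $b$. Equivalently, the signs $\widetilde W_{uv}$ are independent and uniform, $b_u$ is defined by the formula in \textbf{T3} when $j(u)\ge1$, and $b_u$ is a fresh sign otherwise. Block $j$ then carries two independent uniform strings, one from $W$ and one from $\widetilde W$. Name them $w_j^0,w_j^1$ in random order.

Let $\mc{F}$ consist of the background, the colors, the choices in \textbf{T2}, the entries of $W$ outside the blocks, the strings $w_j^0,w_j^1$, and the coins used by $\Alg$ in \textbf{T4}. Let $W(z)$ be the matrix with $w_j^{z_j}$ on block $j$. Then $W=W(z)$ and $W'=W(z')$, where $z'$ is uniform and $z=z'\oplus\zeta$. Given the background, $F\sim\nu$ is independent of $(\mc{F},z',\zeta)$.

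Given $\mc{F}$, the vector $x=\Alg(W')$ is a function of $z'$. Let $\deg(v)$ now denote the degree of $v$ in the union of the blocks. Call $v$ \emph{fragile} if $m_v(W',x)\le2\deg(v)$, and let $T(z')$ be the set of blocks incident to a fragile vertex. We define a second law $\mb{Q}$ by making two changes.
\begin{enumerate}[{\bfseries{Q\arabic{enumi}}}]
\item Given $\mc{F}$, draw $(z',\zeta)$ as in Lemma~\ref{lem:coupling}.
\item Then draw $F$ from $\nu$ conditioned on being beaten by $(W',x)$, provided that this event has $\nu$-measure at least $n^{-12}$. Otherwise draw $F\sim\nu$.
\end{enumerate}
Under $\mb{Q}$, each of $z$ and $z'$ is uniform and independent of $\mc{F}$. Hence the background and $W$ have their original joint law, and $W'$ is a uniform completion. Moreover, given the background and $(W',x,F)$, the colors, the choices in \textbf{T2}, and the unused strings $w_j^{1-z_j'}$ have their original law. By Lemma~\ref{lem:coupling}(iii),
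\begin{equation}\label{eq:density}
d\mb{Q}/d\mb{P}\le n^{13}\quad\text{on the event }\Delta\le\tfrac12\log n.
\end{equation}

\begin{claim}\label{clm:stable}
Under $\mb{Q}$, the vector $x$ is stable for $W$. For fixed $\ell$ and large $n$ we have $\mb{E}_{\mb{Q}}\Delta\le C\lambda\log n$, where $C$ is absolute.
\end{claim}
\begin{proof}
The matrices $W$ and $W'$ agree in the rows of fragile vertices. At any other vertex $v$ the margin changes by at most $2\deg(v)$. This gives stability.

A vertex $v$ is incident only to the blocks $j(v)$ and $c(v)$, so $|T(z')|$ is at most twice the number of fragile vertices. The pair $(W',x)$ is independent of $\mc{E}$ and the blocks. Write $\deg(v)\le\ell+I_v$, where $I_v=|\{u:v\in\Gamma_u\}|$. Given $\mc{E}$ and the colors, each in-neighbor of $v$ selects $v$ independently with probability at most $\ell/D$. Therefore
\[\mb{P}[I_v\ge k]\le\binom nk\Big(\frac{\tau\ell}{2D}\Big)^k\le\frac{\ell^k}{k!}.\]
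Choose $s_0=s_0(\ell)$ with $\sum_{s>s_0}3^s\mb{P}[\ell+I_v\ge s/2]\le1$. Apply Proposition~\ref{prop:relax}(iii) to margins at most $s_0$ and Proposition~\ref{prop:relax}(ii) to larger margins. The expected number of fragile vertices is at most $6400\log n+o(1)$, and Lemma~\ref{lem:coupling}(ii) finishes the proof.
\end{proof}

Let $\kappa$ be the expected absolute value of a sum of $\ell$ independent uniform signs, so that $\kappa\to\infty$ with $\ell$. The following estimate is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:majority}
From $d\ge\ell$ signs with sum $S$, choose $\ell$ uniformly without replacement. Their majority has mean $\kappa S/d+O_\ell(((|S|+\sqrt d)/d)^3)$.
\end{lemma}

\begin{claim}\label{clm:response}
If $\lambda\kappa>5\Lambda$, then the $\mb{Q}$-probability that $(W',x)$ beats $F$ but $\ip{x-F}{b}<\Lambda\sqrt n$ is $o(1)$.
\end{claim}
\begin{proof}
Let $S_{u,j}=\sum_{v\in E_{u,j}}F_vW'_{uv}$. If $F$ is drawn from $\nu$ without conditioning, then Chernoff bounds and union bounds give the following w.o.p. Since \textbf{Q2} costs a factor of at most $n^{12}$, they also hold w.o.p.\ under $\mb{Q}$.
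\begin{enumerate}[{\bfseries{E\arabic{enumi}}}]
\item The bounds on $d_{u,j}$ in \textbf{T2} hold, and all in-degrees in $\mc{E}$ are at most $D$.
\item $|S_{u,j}|\le\sqrt{D/g}\log n$ for all $u,j$.
\item $\sum_{(u,v)\in\mc{E}}s_us_v'W'_{uv}\le3n\sqrt D$ for all $s,s'\in Q$.
\end{enumerate}
Condition on the background and on $(W',x,F)$ such that $(W',x)$ beats $F$. Write $\delta=x-F$ and $\Theta=\Theta(W',x,F)\ge\sqrt n/5$, and let
\[\theta_v=\frac1D\sum_{u:(u,v)\in\mc{E}}\delta_uF_vW'_{uv}.\]
Then $\sum_v\theta_v=\Theta$. By \textbf{E1} and \textbf{E3} we have $|\theta_v|\le2$ and $\sum_v|\theta_v|\le6n/\sqrt D$, so $\sum_v\theta_v^2=o(n)$. For $j\in[g]$ let
\[Y_j=\sum_{u:j(u)=j}\delta_u\on{sign}\sum_{v\in\Gamma_u}F_vW'_{uv},\]
and define $Y_j'$ in the same way with the unused string in place of $W'$. On block $j$, the entries of $\widetilde W$ are those of $W'$ if $\zeta_j=1$ and those of the unused string if $\zeta_j=0$. Hence $\ip\delta b=\Sigma(\zeta)$, where
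\[\Sigma(\zeta)=\sum_{u:j(u)=0}\delta_ub_u+\sum_{j=1}^g\big(\zeta_jY_j+(1-\zeta_j)Y_j'\big).\]
Given colors satisfying \textbf{E1} and \textbf{E2}, the $Y_j'$ have mean zero, and Lemma~\ref{lem:majority} gives
\begin{equation}\label{eq:block}
\mb{E}[Y_j\mid c]=\sum_u\delta_u\frac{d_{u,j}}D\Big(\frac{\kappa S_{u,j}}{d_{u,j}}+O\Big(\frac{\log^3n}{(D/g)^{3/2}}\Big)\Big)=\kappa\sum_{v:c(v)=j}\theta_v+O(n^{0.42}/g).
\end{equation}

Let $\zeta_j^0=\one[U_j<\lambda]$, with $U_j$ as in Lemma~\ref{lem:coupling}. These are independent $\on{Ber}(\lambda)$ variables, independent of $(\mc{F},z',F)$. Given $\zeta^0$ and the colors, $\Sigma(\zeta^0)$ is a sum of independent contributions from the vertices $u$. Its variance is at most $\|\delta\|_2^2\le16R=o(n)$, and by \eqref{eq:block} its mean is $\kappa\sum_v\zeta^0_{c(v)}\theta_v+o(\sqrt n)$. Given only $\zeta^0$, the sum $\sum_v\zeta^0_{c(v)}\theta_v$ has mean $(\Theta/g)\sum_j\zeta_j^0$ and variance $o(n)$. By Chebyshev's inequality, with probability $1-o(1)$,
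\[\Sigma(\zeta^0)=(\lambda\kappa+o(1))\Theta.\]

It remains to replace $\zeta^0$ by $\zeta$. Given the colors, $Y_j$ and $Y_j'$ are sums of independent bounded terms with total variance $O(n/g)$. So is $\sum_{v:c(v)=j}\theta_v$ as a function of the colors, and it has mean $\Theta/g$. By Bernstein's inequality, w.o.p.
\[\max_j(|Y_j|+|Y_j'|)\le\kappa\Theta/g+O(\sqrt{n/g}\log n).\]
The number of coordinates in which $\zeta$ and $\zeta^0$ differ has unconditional mean $\mb{E}_{\mb{Q}}\Delta$. By Claim~\ref{clm:stable} it is at most $\log^2n$ with probability $1-o(1)$. Thus $\Sigma(\zeta)-\Sigma(\zeta^0)=o(\Theta)$, and the claim follows.
\end{proof}

\subsection{Assembling the dichotomy}
\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Choose $\ell$ with $\lambda\kappa>5\Lambda$. Call a background \emph{spread} if $\nu$ gives mass more than $\eps$ to the light vectors.

Suppose that the background of the initial list is spread. With probability $1-o(1)$, at least $\eps n^5/2$ of the $F_i$ are light. Except with probability $n^{10}\cdot n^{-11}$, no light $F_i$ is within distance $R$ of another $F_{i'}$. By Lemma~\ref{lem:drift} and Markov's inequality, with probability $1-o(1)$ only $o(n^5)$ of the $F_i$ move by more than $R/4$ under $\Relax$. So the probability that the background is spread and (a) fails is $o(1)$.

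Let $\mc{B}$ be the set of matrices $W$ for which (b) fails. It remains to bound the probability that $W\in\mc{B}$ and the background is not spread. This probability is the same under $\mb{Q}$. The $\mb{Q}$-probability that the background is not spread and $x$ is light is at most $\eps$. By Lemma~\ref{lem:beat} and Claims~\ref{clm:stable} and~\ref{clm:response}, outside a further event of $\mb{Q}$-probability $2C\lambda+o(1)$, a background which is not spread leads to both \eqref{eq:good} and $\Delta\le\frac12\log n$. But \eqref{eq:density} gives
\[\mb{Q}\big[W\in\mc{B},\ \eqref{eq:good},\ \Delta\le\tfrac12\log n\big]\le n^{13}\,\mb{P}[W\in\mc{B},\ \eqref{eq:good}]\le n^{-1}.\]
The required probability is therefore at most $(1+2C)\eps+o(1)$.
\end{proof}

\section{Hitting the target}\label{sec:hit}
The two cases of Theorem~\ref{thm:dichotomy} lead to the same kind of object. Write $d_\pm(x,x')=\min(d(x,x'),d(x,-x'))$.

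\begin{definition}
Let $0<\gamma<1/10$. A \emph{$\gamma$-sampler} consists of a vector $F\in Q$, a number $\psi\ge13/\gamma$, and a randomized map $\mc{O}\colon Q\to Q\cup\{\bot\}$ with the following properties.
\begin{enumerate}[{\bfseries{S\arabic{enumi}}}]
\item For uniform $b$ we have $\mb{P}[\mc{O}(b)\ne\bot]\ge1/2$. All outputs in $Q$ have the same parity.
\item If $x=\mc{O}(b)\ne\bot$, then $|\ip Fb|\le\gamma\psi\sqrt n/4$ and $|\ip{x-F}{b}-\psi\sqrt n|\le\gamma\psi\sqrt n/2$.
\item Let $(b,b')$ be $\rho$-correlated with $|\rho|\le\gamma/10$, and let $x=\mc{O}(b)$ and $x'=\mc{O}(b')$ use independent coins. Then
\[\mb{E}\bigg[\one\big[x,x'\ne\bot,\ |\ip x{b'}|\ge\gamma\psi\sqrt n\big]\sqrt{\frac n{1+d_\pm(x,x')}}\bigg]\le\gamma.\]
\end{enumerate}
\end{definition}

For $y,r\in Q$ and $|a|+|\beta|\le1$, let $\pi_{a,\beta}$ be the product measure on $Q$ under which $\mb{E}b_i=ay_i+\beta r_i$. Note that $\ip xy\bmod4$ is determined by the parities of $x$ and $y$.

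\begin{theorem}\label{thm:hit}
For every $\eps>0$ there is $\gamma>0$ such that the following holds for every $\gamma$-sampler. Let $t\in\{-1,0,1\}$ satisfy $t\equiv n\pmod2$. Let $\mc{Y}$ be the half of $Q$ consisting of those $y$ with $\ip xy\equiv t\pmod4$ for the outputs $x$. Then for all but an $\eps$ fraction of $(y,r)\in\mc{Y}\times Q$, there are $a,\beta\in[-1/4,1/4]$ such that for $b\sim\pi_{a,\beta}$ and $x=\mc{O}(b)$,
\[\mb{P}[x\ne\bot,\ \ip xy=t,\ \ip xr\ge0]\ge1/n.\]
\end{theorem}

\subsection{A local limit computation}
Let $\varphi$ be the standard normal density. If $S$ is a sum of $k$ independent signs whose means are at most $1/2$ in absolute value, and $j\equiv k\pmod2$, then
\begin{equation}\label{eq:llt}
\mb{P}[S=j]=\frac2{\sqrt k}\bigg(\varphi\Big(\frac{j-\mb{E}S}{\sqrt k}\Big)+o(1)\bigg),\qquad\mb{P}[S=j]\le\frac C{\sqrt{1+k}}\exp\bigg(-\frac{(j-\mb{E}S)^2}{C(1+k)}\bigg).
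\end{equation}
The first is the classical local limit theorem, which holds uniformly as $k\to\infty$ and the means tend to zero. For the second, split $S$ in half, and apply Hoeffding's inequality to one half and the usual $O(k^{-1/2})$ bound on point probabilities to the other.

\begin{proof}[Proof of Theorem~\ref{thm:hit}]
Fix $\eta\in(0,1/10)$. In this proof $o(1)$ refers to $\gamma\to0$ with $\eta$ fixed, uniformly over samplers. By \textbf{S2} we have $\ip xb=(1+o(1))\psi\sqrt n$, which also forces $n\to\infty$. Let $\chi\colon\mb{R}\to[0,1]$ be continuous, supported on $\eta\le|u|\le1/\eta$, and equal to $1$ on $2\eta\le|u|\le1/(2\eta)$. Then $\int\chi\varphi\ge1-2\eta$. Put $\beta=1/(\eta\psi)$ and
\[Z(y,r)=\frac{\sqrt n}2\int\chi(u)\,\mb{P}_{b\sim\pi_{u/\psi,\beta}}[x\ne\bot,\ \ip xy=t]\,du.\]
Define $Z_0$ in the same way with the added condition $\ip xr<0$. Let $y,r$ be uniform, and let $p\ge1/2$ be the probability in \textbf{S1}.

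\emph{First moments.} Write $a=u/\psi$. The vector $b$ is uniform, and given $(b,x)$ the $y_i$ are independent with means $ab_i$. So $\ip xy$ has conditional mean $(u+o(1))\sqrt n$, and \eqref{eq:llt} gives $\mb{E}Z=p\int\chi\varphi+o(1)$. Given also $y$, the $r_i$ are independent with means $\beta(b_i-ay_i)/(1-a^2)$. If $\ip xy=t$, then $\ip xr$ has mean $(1+o(1))\sqrt n/\eta$ and variance at most $n$. Hence $\mb{E}Z_0\le2\eta^2+o(1)$.

\emph{Second moment.} Take two replicas $(b,x)$ and $(b',x')$, independent given $(y,r)$, with parameters $a=u/\psi$ and $a'=u'/\psi$. The pair $(b,b')$ is $\rho$-correlated with
\[\rho=aa'+\beta^2=(w+\eta^{-2})/\psi^2=O(\gamma^2),\qquad w=uu'.\]
Given the replicas, the $y_i$ are independent with means
\begin{equation}\label{eq:posterior}
\frac{ab_i+a'b_i'}{1+\rho b_ib_i'}=\frac{a-\rho a'}{1-\rho^2}\,b_i+\frac{a'-\rho a}{1-\rho^2}\,b_i'.
\end{equation}
The point is that the law of the replicas depends on $(u,u')$ only through $w$. We may therefore integrate along the hyperbola $uu'=w$ with the replicas held fixed:
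\[\mb{E}Z^2=\int\mb{E}_{\rho(w)}\big[\one[x,x'\ne\bot]J(w)\big]dw,\qquad J(w)=\frac n4\int\chi(u)\chi(w/u)\,\Pi\,\frac{du}{|u|}.\]
Here $\eta^2\le|w|\le\eta^{-2}$, and $\Pi$ is the conditional probability that $\ip xy=\ip{x'}y=t$.

Let $S_\pm=\ip{(x\pm x')/2}{y}$. These are conditionally independent sums of $k_-=d(x,x')$ and $k_+=n-k_-$ signs, and $\Pi=\mb{P}[S_-=0]\,\mb{P}[S_+=t]$. Since $x$ and $x'$ have the same parity, $k_-$ is even and $k_+\equiv t\pmod2$. By \eqref{eq:llt} we always have $J(w)=O(\sqrt{n/(1+d_\pm(x,x'))})$. Call the replicas \emph{regular} if $|\ip x{b'}|$ and $|\ip{x'}b|$ are both less than $\gamma\psi\sqrt n$. By \textbf{S3}, replicas which are not regular contribute $o(1)$ to $\mb{E}Z^2$.

For $q\in[-1,1]$, let $(V,V')$ be standard normal variables with correlation $q$. Let $G(\cdot,q)$ be the density of the measure $A\mapsto\mb{E}[\chi(V)\chi(V')\one[VV'\in A]]$, so that $G\ge0$ and $\int G(w,q)\,dw\le1$. We prove the following in Appendix~\ref{app}.

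\begin{claim}\label{clm:hyperbola}
The function $G$ is continuous. Uniformly over $w$ and over regular replicas, $J(w)=2G(w,q)+o(1)$, where $q=\ip x{x'}/n$.
\end{claim}

For each integer $j\ge0$ we have $\mb{E}_\rho[\one[x,x'\ne\bot]q^j]=\mb{E}_\rho\ip{f(b)}{f(b')}$, where
\[f(b)=\mb{E}\big[\one[x\ne\bot](x/\sqrt n)^{\otimes j}\mid b\big]\]
has norm at most $1$. By the Fourier expansion of $f$, this differs from its value at $\rho=0$ by at most $|\rho|$. Approximating $G$ uniformly by a polynomial, we may thus replace $\rho(w)$ by $0$, and we obtain
\[\mb{E}Z^2\le2\,\mb{E}_0\bigg[\one[x,x'\ne\bot]\int G(w,q)\,dw\bigg]+o(1)\le2p^2+o(1).\]

The variable $Z$ vanishes unless $y\in\mc{Y}$, so $\mb{E}[(Z-2p)^2\mid y\in\mc{Y}]\le16\eta p^2+o(1)$. Hence $Z\ge1/2$ and $Z_0\le1/4$ for all but an $O(\eta)+o(1)$ fraction of $\mc{Y}\times Q$. For such $(y,r)$, some $u$ in the support of $\chi$ gives the desired event probability at least $\eta/(4\sqrt n)\ge1/n$. It remains to choose $\eta$ and then $\gamma$ small enough.
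\end{proof}

\subsection{Constructing samplers}
We begin with two observations. First, $|\ip Fb|\le\gamma\psi\sqrt n/4$ for at least $9/10$ of all $b$, by Chebyshev's inequality. Second, suppose that \textbf{S2} holds and that all outputs are within distance $k$ of $F$. The event in \textbf{S3} then requires $\ip{x-F}{b'}$ to deviate by at least $\gamma\psi\sqrt n/2$ from its mean $\rho\ip{x-F}{b}$ given $(b,x)$. By Hoeffding's inequality, this has probability at most
\begin{equation}\label{eq:cross}
2\exp\big(-\gamma^2\psi^2n/(32k)\big).
\end{equation}

\begin{lemma}\label{lem:spread}
For every $\gamma$ there is $K\ge1$ such that the following holds for large $n$. If $X\subseteq Q$ consists of $2n^4$ vectors at pairwise distance at least $Kn/(2\log n)$, then there is a $\gamma$-sampler with outputs in $X\cup\{\bot\}$.
\end{lemma}
\begin{proof}
Keep $n^4$ vectors of the same parity, and let $L=\sqrt{\log n}$. Either $n^2$ of them lie in a ball of radius $n/L$, or $n^2$ of them are at pairwise distance more than $n/L$. In both cases we obtain $\sigma\ge Kn/(2\log n)$ and a set $X'$ of $n^2$ vectors whose pairwise distances lie in $[\sigma,4\sigma L]$. Fix $F\in X'$, and form $n^{3/2}$ disjoint groups of size $\sqrt n$ in $X'$. For a group $A$ let $M_A(b)=\max_{x\in A}\ip{x-F}{b}$.

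Sudakov's minoration for Bernoulli sums \cite[Chapter~6]{Tal21} states that if $N$ vectors $t_i$ satisfy $\|t_i\|_\infty\le2$ and have pairwise Euclidean distances at least $s$, then $\mb{E}\max_i\ip{t_i}{b}\ge c\min(s\sqrt{\log N},s^2)$ for an absolute $c>0$. Hence $\mb{E}M_A=\Omega(\sqrt{\sigma\log n})=\Omega(\sqrt{Kn})$. The Efron--Stein inequality gives $\on{Var}M_A=O(\sigma L)=o((\mb{E}M_A)^2)$. By pigeonholing, there is $\psi$ such that at least $n^{1.4}$ groups have $\mb{E}M_A=(1+o(1))\psi\sqrt n$. We have $\psi\ge13/\gamma$ if $K$ is large.

Let $\mc{O}(b)$ choose one of these groups at random and return a maximizer if it satisfies \textbf{S2}, and $\bot$ otherwise. Then \textbf{S1} holds. For each $x\in X'$, at most two $x'\in X'$ have $d_\pm(x,x')<\sigma/2$. The group of $x'$ is chosen independently of $x$, so such pairs contribute at most $2n^{-1.4}\sqrt n$ to \textbf{S3}. By \eqref{eq:cross} with $k=4\sigma L$, the other pairs contribute at most $2\sqrt{\log n}\exp(-\Omega(\gamma^2L))=o(1)$.
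\end{proof}

\begin{lemma}\label{lem:cluster}
Let $\Lambda=200\sqrt K/\gamma$ and let $n$ be large. Fix $W$ and a setup for which \eqref{eq:good} has probability at least $n^{-15}$ when $b$ is uniform. Then there is a $\gamma$-sampler $\mc{O}$, whose outputs in $Q$ are stable for $W$, with the following property. For all $b^*,x\in Q$, the trial run on a $\frac12$-correlated copy of $b^*$ returns $x$ with probability at least $n^{-53}\mb{P}[\mc{O}(b^*)=x]$.
\end{lemma}
\begin{proof}
By pigeonholing, there is a subevent $\mc{G}$ of \eqref{eq:good}, of probability at least $2n^{-17}$, on which the parity of $x$ is fixed and $\ip{x-F}{b}$ takes a fixed value $2\psi\sqrt n$. Here $\psi\ge100\sqrt K/\gamma$. The set $\mc{S}$ of those $b$ with $\mb{P}[\mc{G}\mid b]\ge n^{-17}$ has measure at least $n^{-17}$.

Let $(b^*,b)$ be $\frac12$-correlated. The reverse hypercontractive inequality \cite[Theorem~3.4]{MORSS06} gives
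\[\mb{P}[b\in\mc{S},\ b^*\in\mc{T}]\ge\mb{P}[b\in\mc{S}]^2\,\mb{P}[b^*\in\mc{T}]^2\quad\text{for all }\mc{T}\subseteq Q.\]
Taking $\mc{T}=\{b^*:\mb{P}[b\in\mc{S}\mid b^*]<n^{-35}\}$, we see that $\mb{P}[\mc{G}\mid b^*]\ge n^{-52}$ for all but a $1/n$ fraction of $b^*$.

Given $(b,x)$ satisfying $\mc{G}$, the variable $\ip{x-F}{b^*}$ has mean $\psi\sqrt n$. It deviates from this by more than $\gamma\psi\sqrt n/2$ with probability at most \eqref{eq:cross} for $k=4R$, which is at most $2n^{-78}$. So for at least half of all $b^*$, the event that $\mc{G}$ holds and $(b^*,x)$ satisfies \textbf{S2} has conditional probability at least $n^{-53}$. For such $b^*$, let $\mc{O}(b^*)$ have the law of $x$ conditioned on this event. For all other $b^*$, let $\mc{O}(b^*)=\bot$. By \eqref{eq:cross}, the expectation in \textbf{S3} is at most $2n^{-78}\sqrt n$.
\end{proof}

\subsection{Finishing the proof}
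\begin{proof}[Proof of Theorem~\ref{thm:spin}]
The algorithm computes the initial list and then runs $n^{80}$ independent trials, keeping every output which is stable for $W$. Each trial chooses, uniformly at random, an odd $\ell\le\log n$, an integer $1/\lambda\in[2,\log n]$, and multiples $a,\beta$ of $1/n$ in $[-1/4,1/4]$. It then draws $b\sim\pi_{a,\beta}$.

Fix $\eps>0$. Choose $\gamma$ by Theorem~\ref{thm:hit}, then $K$ by Lemma~\ref{lem:spread}, then $\Lambda$ by Lemma~\ref{lem:cluster}, and finally $\lambda,\ell$ by Theorem~\ref{thm:dichotomy}. Let $p_n=1$ for odd $n$ and $p_n=1/2$ for even $n$. Call $x$ a \emph{solution} if it satisfies the conditions on $\ip xy$ and $\ip xr$ in the theorem. Say that a sampler \emph{serves} $(y,r)$ if, for some $a,\beta\in[-1/4,1/4]$, its output on $b\sim\pi_{a,\beta}$ is a solution with probability at least $1/n$. By Theorem~\ref{thm:hit}, every $\gamma$-sampler serves at least a $p_n-\eps$ fraction of all pairs. Indeed, for even $n$ we take $t=0$. For odd $n$ we take $t=-1$, and also $t=1$ with $r$ replaced by $-r$; the two sets $\mc{Y}$ partition $Q$.

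The two cases of Theorem~\ref{thm:dichotomy} do not involve $(y,r)$. In case (a), Lemma~\ref{lem:spread} shows that the initial list contains a solution for at least a $p_n-\eps$ fraction of pairs.

In case (b), a random setup satisfies the hypothesis of Lemma~\ref{lem:cluster} with probability at least $n^{-15}$. By averaging, at least a $p_n-2\eps$ fraction of pairs $(y,r)$ are served by at least an $\eps$ proportion of the resulting samplers. Fix such a pair. A $\frac12$-correlated copy of a sample from $\pi_{a,\beta}$ has law $\pi_{a/2,\beta/2}$. Rounding these parameters to multiples of $1/n$ changes the probability of each $b$ by a bounded factor. Hence a single trial returns a stable solution with probability at least
\[\Omega\big((\log n)^{-2}\cdot\eps n^{-15}\cdot n^{-2}\cdot n^{-53}\cdot n^{-1}\big)\ge n^{-72},\]
and with probability $1-o(1)$ some trial succeeds.

The algorithm therefore succeeds with probability at least $p_n-O(\eps)-o(1)$. It does not depend on $\eps$, so the theorem follows.
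\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G\sim\mb{G}(N,1/2)$, and let $B$ be the matrix with entries $+1$ on edges, $-1$ on non-edges, and $0$ on the diagonal. For the partition given by $\xi\in\{\pm1\}^N$, with $M=\sum_v\xi_v$, we have
\begin{equation}\label{eq:translate}
2(\on{own}(v)-\on{opp}(v))=m_v(B,\xi)+\xi_vM-1.
\end{equation}
Let $B^*\in\{B,-B\}$. We claim that with probability $1-o(1)$ we can find $\xi$ with $|M|\le1$ and $m_v(B^*,\xi)\ge|M|-1$ for all $v$. For $B^*=-B$, \eqref{eq:translate} then gives $\on{opp}(v)\ge\on{own}(v)$. For $B^*=B$ it gives $\on{own}(v)\ge\on{opp}(v)-1$, which is equivalent to $\on{own}(v)\ge\lfloor\deg(v)/2\rfloor$.

We use the standard gauge symmetry. Let $n$ be the largest odd integer at most $N$. Choose $y\in Q$ uniformly and set $W_{uv}=y_uy_vB^*_{uv}$ for $u,v\le n$. If $N$ is even set $r_v=y_vB^*_{Nv}$, and otherwise choose $r$ uniformly. Then $W,y,r$ are independent and uniform. Take $x$ from Theorem~\ref{thm:spin} and put $\xi_v=x_vy_v$ for $v\le n$. If $N$ is odd, then $|M|=1$ and all margins are nonnegative. If $N$ is even, put $\xi_N=-\ip xy$. Then $M=0$, the margin of vertex $N$ is $-\ip xy\ip xr\ge0$, and every other margin is at least $-1$. This proves the claim.

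Finally, for even $N$, apply the same transformation with $n=N$, $B^*=B$, and uniform $r$. With probability at least $1/2-o(1)$ we obtain $\xi$ with $M=0$ and nonnegative margins. The margins are odd, so \eqref{eq:translate} shows that this bisection is friendly.
\end{proof}

\appendix
\section{Deferred calculations}\label{app}
\begin{proof}[Proof of Lemma~\ref{lem:majority}]
The multilinear expansion of the majority of $\ell$ signs has only terms of odd degree, and its linear coefficients sum to $\kappa$. A product of $k$ distinct sampled signs has mean $e_k/\binom dk$, where $e_k$ is the $k$th elementary symmetric polynomial of the $d$ given signs. Their $i$th power sum is $S$ for odd $i$ and $d$ for even $i$, so it is at most $(|S|+\sqrt d)^i$ in absolute value. Newton's identities give $e_k=O_k((|S|+\sqrt d)^k)$. The linear terms contribute $\kappa S/d$, and the terms of degree at least $3$ give the stated error.
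\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:hyperbola}]
Write $u'=w/u$, and let $f_q$ be the density of $(V,V')$ when $|q|<1$. Then
\[G(w,q)=\int\chi(u)\chi(u')f_q(u,u')\frac{du}{|u|},\qquad2f_q(u,u')=\frac1{\sqrt{c_+c_-}}\,\varphi\Big(\frac{u+u'}{2\sqrt{c_+}}\Big)\varphi\Big(\frac{u-u'}{2\sqrt{c_-}}\Big),\]
where $c_\pm=(1\pm q)/2$. At the endpoints,
\[G(w,\pm1)=\one[\pm w>0]\sum_{u^2=|w|}\frac{\chi(u)\chi(u')\varphi(u)}{2|u|}.\]
For regular replicas we have $k_\pm=c_\pm n$, and \textbf{S2} gives $k_\pm\ge|\ip{(x\pm x')/2}{b}|\ge\sqrt n$. By \eqref{eq:posterior}, \textbf{S2}, and regularity,
\[s_\pm(u):=\frac{\mb{E}S_\pm}{\sqrt n}=\frac{\alpha_\pm u\pm\alpha'_\pm u'}2,\]
where the coefficients $\alpha_\pm,\alpha'_\pm=1+o(1)$ depend on the replicas and on $w$ but not on $u$. By compactness, it suffices to consider sequences along which $\gamma\to0$, $w\to w_0$, and $q\to q_0$, and to prove that $J(w)\to2G(w_0,q_0)$.

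If $|q_0|<1$, then \eqref{eq:llt} gives $(n/4)\Pi\to2f_{q_0}(u,w_0/u)$ uniformly on the support of the integrand, as required.

Suppose that $q_0=1$. On that support, \eqref{eq:llt} gives $(\sqrt n/2)\mb{P}[S_+=t]=\varphi((u+u')/2)+o(1)$ and
\[\frac{\sqrt n}2\,\mb{P}[S_-=0]=\frac{\varphi(s_-/\sqrt{c_-})+o(1)}{\sqrt{c_-}},\qquad\frac{\sqrt n}2\,\mb{P}[S_-=0]\le\frac{C'}{\sqrt{c_-}}e^{-s_-^2/(C'c_-)},\]
where $c_-\to0$. If $w_0<0$, then $|s_-|\ge\eta/2$ on the support, so $J(w)\to0$. If $w_0>0$, then $s_-$ is strictly increasing on each half-line. It vanishes at $u=\pm\sqrt{w_0}+o(1)$, where its derivative is $1+o(1)$. Changing variables to $s_-/\sqrt{c_-}$ and using dominated convergence, we obtain
\[J(w)\to\sum_{u^2=w_0}\frac{\chi(u)^2\varphi(u)}{|u|}=2G(w_0,1).\]
The case $q_0=-1$ is the same with $S_+$ and $S_-$ exchanged, since $t/\sqrt{k_+}\to0$. Finally, the same computation with $2f_q$ in place of $(n/4)\Pi$ shows that $G$ is continuous.
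\end{proof}

\end{document}
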